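\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb, amsmath, amsthm, enumitem, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\newtheorem{corolletter}[thmletter]{Corollary}
\newtheorem{propletter}[thmletter]{Proposition}

\newcommand{\p}[1]{\medskip\noindent{\bfseries #1.}}
\newcommand{\emo}{\operatorname{End}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\fix}{\operatorname{Fix}}
\newcommand{\core}{\operatorname{core}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\tX}{\widetilde X}
\newcommand{\tZ}{\widetilde Z}

\title[Fixed points in polynomial time]{Fixed points and stable images of free group endomorphisms in polynomial time}
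\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each $n$ we give a polynomial-time algorithm which computes the fixed subgroup and the stable image of any endomorphism of the free group $F_n$, with bases output as straight-line programs. For automorphisms we prove that the fixed subgroup has a basis of polynomial length. We also show that the fixed subgroup cannot be computed in this form in time polynomial in $n$.
\end{abstract}

\maketitle

\section{Introduction}
Let $F=F_n$ be the free group of rank $n$, with a fixed basis. The \emph{fixed subgroup} of $\psi\in\emo(F)$ is
\[
\fix(\psi):=\{x\in F\mid \psi(x)=x\}.
\]
Its rank is at most $n$, by Bestvina and Handel for automorphisms \cite{BH92} and by Imrich and Turner in general \cite{IT89}. In 1984 Stallings asked whether this rank can be computed \cite{Sta87}. Algorithms producing a basis were found for automorphisms by Bogopolski and Maslakova \cite{BM16} and by Feighn and Handel \cite{FH18}, for endomorphisms of $F_2$ by Ciobanu and Logan \cite{CL22}, and for endomorphisms in every rank by Mutanguha \cite{Mut}. In contrast, Carvalho has shown that triviality of the equaliser of two free group homomorphisms is undecidable \cite{Car26}.

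As far as we know, none of these algorithms comes with a polynomial bound on its running time. The algorithm of \cite{CL22}, for instance, runs two unbounded searches in parallel. This leaves the quantitative form of Stallings' question.

\begin{question}
Can the rank of $\fix(\psi)$, and a basis, be computed in polynomial time?
\end{question}

The input is the list of images of the basis, written out in full, and $\|\psi\|$ denotes the length of the longest. Recall that a \emph{straight-line program} is a context-free grammar generating a single word. Our main result answers the question in every fixed rank.

\begin{thmletter}\label{thm:main}
For each $n$ there is a polynomial-time algorithm with input $\psi\in\emo(F_n)$ and output the rank of $\fix(\psi)$ and straight-line programs for a basis of $\fix(\psi)$.
\end{thmletter}

\p{Stable images}
The \emph{stable image} of $\psi$ is $\psi^\infty(F):=\bigcap_{i\ge0}\psi^i(F)$. It contains $\fix(\psi)$, it has rank at most $n$, and $\psi$ restricts to an automorphism of it \cite{IT89}. Its computability was proved in \cite{CL22} for $n=2$ and in \cite{Mut} for all $n$.

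\begin{thmletter}\label{thm:stable}
For each $n$ there is a polynomial-time algorithm with input $\psi\in\emo(F_n)$ and output straight-line programs for a basis of $\psi^\infty(F_n)$, together with the restriction of $\psi$ written out in full in this basis.
\end{thmletter}

\p{Lengths of fixed points}
Theorem \ref{thm:stable} reduces Theorem \ref{thm:main} to automorphisms, where no compression is needed. Most of the paper is taken up by the following bounds, which are proved together by induction on $n$.

\begin{thmletter}\label{thm:bounds}
For each $n$ there is a constant $c$ such that the following hold for all $L\ge2$ and all $\Phi\in\aut(F_n)$ with $\|\Phi\|\le L$.
\begin{enumerate}[label=(\roman*)]
\item\label{F} $\fix(\Phi)$ has a basis whose elements have length at most $L^c$.
\item\label{T} If $|y^{-1}\Phi(y)|\le L$ then the coset $\fix(\Phi)y$ contains an element of length at most $L^c$.
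\item\label{S} Let $\theta(w)=u\Phi(w)v$. If $u$, $v$, $x$ and $\theta^M(x)$ have length at most $L$, where $M\geq0$, then $M\le L^c$ or $x$ is $\theta$-periodic.
\item\label{Q} Let $M\le L$ and $x_{k+1}=u_k\Phi(x_k)v_k$ for $0\le k<M$. If $x_0$, $x_M$ and all the $u_k,v_k$ have length at most $L$, then every $x_k$ has length at most $L^c$.
\end{enumerate}
\end{thmletter}

This also applies to the twisted conjugacy problem and the orbit problem, shown to be decidable in \cite{BMMV06} and \cite{Bri10} respectively.

\begin{corolletter}\label{cor:aut}
For each $n$ there are polynomial-time algorithms with input $\Phi\in\aut(F_n)$ and $u,v\in F_n$ which write out a basis of $\fix(\Phi)$ in full, decide whether $v=w^{-1}u\Phi(w)$ for some $w\in F_n$, and decide whether $v=\Phi^M(u)$ for some $M\ge0$.
\end{corolletter}

\p{Why fix the rank?}
The strongest form of Theorem \ref{thm:main} would be polynomial in $n$ too. This is false, because the output can be too large.

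\begin{propletter}\label{prop:lower}
For infinitely many $n$ there is $\Phi\in\aut(F_n)$ with $\|\Phi\|\le n$ and $\fix(\Phi)\ne1$, such that the least size of a straight-line program for a non-trivial element of $\fix(\Phi)$ grows faster than every polynomial in $n$.
\end{propletter}

We do not estimate the exponents in our results, and two questions are left open. We do not know whether Theorem \ref{thm:bounds}\ref{F} holds for non-surjective endomorphisms, which would remove the straight-line programs from Theorem \ref{thm:main}. Nor do we know whether the rank alone can be found in time polynomial in both $n$ and $\|\psi\|$.

\p{Related work}
The closest quantitative result that we know is due to Clay, Mangahas and Pettet \cite{CMP15}, who bound the volume of a free factor on which an automorphism acts fully irreducibly. Part \ref{Q} of Theorem \ref{thm:bounds} is a relative of Brinkmann's convexity theorem \cite{Bri03}, in which the constant depends on $\Phi$. We borrow the separation of long from short edges in Stallings graphs from Mutanguha \cite{Mut21,Mut}, attracting neighbourhoods from Bestvina, Feighn and Handel \cite{BFH00}, and induction over point stabilisers of a limit tree from Gaboriau, Jaeger, Levitt and Lustig \cite{GJLL98}. The final algorithm uses the graph of Goldstein and Turner \cite{GT86}. Foldings with compressed labels were developed by Linton \cite{Lin}; we need only an easy case, which we prove.

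\p{Conventions}
Throughout, $L\ge2$ bounds the norm of the given endomorphism. A number is \emph{bounded} if it is at most a constant depending only on $n$, and \emph{small} if it is at most $L^c$ with $c$ bounded. A word, path or map is small if its length or norm is, and two points are \emph{near} if their distance is small. Since $L$ may be increased, a statement proved for data of size at most $L$ holds for all small data. We make only a bounded number of such increases.

\p{Outline of the paper}
Theorem \ref{thm:stable} is proved in Section \ref{sec:stable}. Section \ref{sec:prelim} collects preliminaries on automorphisms. In Section \ref{sec:small} we show that a bounded power of any automorphism has a small representative, which either preserves a one-edge free splitting or is a train track map relative to a subgraph. Section \ref{sec:nielsen} studies cancellation under such maps, and Section \ref{sec:proof} proves Theorem \ref{thm:bounds}. These representatives serve only to prove the bounds and are never computed. Section \ref{sec:algo} proves Corollary \ref{cor:aut}, Theorem \ref{thm:main} and Proposition \ref{prop:lower}.

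\section{Computing stable images in $F_n$}\label{sec:stable}
Let $T$ be the Cayley tree of $F$, with vertex set $F$, and let $R=T/F$. An endomorphism $\psi$ extends linearly over edges to a map $T\to T$. If $\psi$ is injective then this map factors through at most $C:=n\|\psi\|$ orbits of folds, which gives \emph{bounded cancellation} (see \cite{Coo87} and \cite[Lemma 3.1]{BFH97}):
\begin{equation}\label{eq:bcc}
q\in[p,p']\quad\Longrightarrow\quad d(\psi q,[\psi p,\psi p'])\le C.
\end{equation}
In particular, $\psi$ sends the median of three points to within $C$ of the median of their images.

We write $\Gamma(K)$ for the based Stallings graph of $K\le F$, which is the quotient by $K$ of the convex hull of $K\subset T$. The \emph{core} of a graph is the union of its immersed loops. A map of trees is \emph{monotone} if it sends vertices to vertices and $b\in[a,c]$ implies $f(b)\in[f(a),f(c)]$.

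\subsection{Long and short arcs}
\begin{lemma}\label{lem:gap}
Let $\psi$ be injective, let $g\in F$ and $\tau(p)=g\psi(p)$, and let $B\le F$ satisfy $g\psi(B)g^{-1}\le B$. Let $T'\subset T$ be a $B$-invariant subtree. Let $V$ be a $B$-invariant set of vertices of $T'$, containing those of valence other than two, which cuts $T'$ into a bounded number of orbits of finite arcs. Suppose each $v\in V$ has some $v^*\in V$ with $d(\tau v,v^*)\le\varepsilon$, where $\varepsilon$ is small.

For every small $D$ there is a small $\rho\ge D$ such that $v\mapsto v^*$ induces a monotone map $f$ of the tree $Y$ obtained from $T'$ by collapsing the arcs of length at most $\rho$. If $\psi$ is an automorphism with small inverse and the hypotheses also hold for $\tau^{-1}$, then we may arrange that $f$ is an automorphism of $Y$.
\end{lemma}

\begin{proof}
The arcs have a bounded number of lengths. So there is a small $\rho\ge D$ such that no arc has length in $(\rho,\rho']$, where $\rho'=L\rho+C+2\varepsilon$. Points of $V$ at distance at most $\rho'$ then have the same image in $Y$. Hence $v\mapsto v^*$ is well defined on the vertices of $Y$, and independent of the choice of $v^*$. If $u,v,w\in V$ and $u\in[v,w]$ then $u^*$ is within $C+2\varepsilon$ of $[v^*,w^*]$, and the closest point of this segment belongs to $V$. So $f$ is monotone. For the last statement, enlarge $\rho'$ so that one $\rho$ serves both $\tau$ and $\tau^{-1}$, and the induced maps are mutually inverse.
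\end{proof}

We call the collapsed arcs \emph{short} and the others \emph{long}.

\begin{lemma}\label{lem:compress}
Let $K'\le K$ have the same finite rank, and suppose no intermediate subgroup has smaller rank. Let $E$ be a set of edges of $\Gamma(K)$, each with exactly one preimage in $\Gamma(K')$. Delete these open edges and their preimages to obtain graphs $U$ and $U'$. Then the immersion $U'\to U$ induces a bijection of tree components, and maps $\core U'$ onto $\core U$. If $K'\ne K$ then $\core U'$ has more edges than $\core U$.
\end{lemma}

\begin{proof}
We have $\chi(U')=\chi(U)$. Every component of $U$ has non-empty preimage, and the preimage of a tree is a forest. So the numbers of tree components satisfy $m'\ge m$. Let $W\subset\core U$ be the image of $\core U'$. Gluing $W$ to $\Gamma(K')$ along $\core U'\to W$ gives a graph whose fundamental group maps onto an intermediate subgroup. By hypothesis, therefore,
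\[
\chi(W)\le\chi(\core U')=\chi(U)-m'\le\chi(U)-m=\chi(\core U).
\]
A subgraph $W$ of a core graph has $\chi(W)\ge\chi(\core U)$, with equality only if it is obtained by deleting circle components. Thus $m'=m$. The preimage of the component of $U$ containing a deleted circle would supply a further tree, so $W=\core U$.

The two cores have equal Euler characteristic. If they have equally many edges then the map between them is an isomorphism. In that case $U'\to U$, and hence $\Gamma(K')\to\Gamma(K)$, is a homotopy equivalence, and $K'=K$.
\end{proof}

\subsection{The stable image as a subgraph}
Let $\psi$ be injective and $H=\psi^\infty(F)$. Call $K\le F$ \emph{admissible} if it has rank at most $n$, contains $H$, and satisfies $\psi(K)\le K$. No bound on the size of $\Gamma(K)$ is assumed.

\begin{proposition}\label{prop:time}
There is a small $J$ such that $\Gamma(H)\to\Gamma(\psi^J(K))$ is an embedding for every admissible $K$.
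\end{proposition}

\begin{proof}
We induct on the rank of $K$. Put $K_i=\psi^i(K)$ and $\Gamma_i=\Gamma(K_i)$. If $K_1=K$ then $K=H$, so assume $K_1\ne K$. Note that if $\Gamma(H)$ embeds in the graph of a subgroup, then it embeds in the graph of every intermediate subgroup. We first make two reductions.

(a) If $K_i$, for some small $i$, lies in an admissible subgroup of smaller rank, then we are done by induction. Every subgroup between $K_1$ and $K$ is invariant and contains $H$. So we may assume that Lemma \ref{lem:compress} applies to $K_1\le K$, and hence to each $K_{i+1}\le K_i$.

(b) Suppose that for some small $i$ a proper connected subgraph of $\Gamma_i$, containing the base point, has admissible fundamental group $A$. Then $A$ has smaller rank than $K$. The graph $\Gamma(K_{i+m}\cap A)$ is a subgraph of $\Gamma_{i+m}$, so $A_m=\psi^{-m}(A)\cap K_i$ is a free factor of $K_i$. These free factors increase and $A_{m+1}=\psi^{-1}(A_m)\cap K_i$, so $A_m=A_n$ for $m\ge n$. If $A_n=K_i$ then (a) applies to $A$. Otherwise $A_n$ is admissible of smaller rank, and $\Gamma(\psi^m(A_n))$ is a subgraph of $\Gamma_{i+m}$ for all $m\ge n$. Again we are done by induction.

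It remains to show that (b) applies at some small time. Call an edge of $\Gamma_i$ \emph{frozen} if it has exactly one preimage in $\Gamma_j$ for every $j\ge i$.

\emph{Claim. There is a small $\rho_1$ with this property: if (b) does not apply at time $i$, then $\Gamma_i$ has a set $P$ of frozen edges such that $\core(\Gamma_i-P)$ has at most $\rho_1$ edges.}

Apply Lemma \ref{lem:gap} to the convex hull of $K_i$, taking for $V$ the branch points and the points of $K_i$. We obtain a monotone $f\colon Y\to Y$ fixing the base vertex $y_0$. Let $Y_H$ be the convex hull of $Hy_0$; then $f(Y_H)=Y_H$. So the short arcs of $\Gamma_i$, together with the long arcs crossed by $H$, form a subgraph whose base component has invariant fundamental group. As (b) does not apply, $H$ crosses every long arc.

For long arcs $e,e'$ of $\Gamma_i$, let $M(e,e')$ count the crossings of $e'$ by $f(e)$. Let $w(e)\ge1$ count the $H$-orbits of edges of $Y_H$ over $e$. Each edge of $Y_H$ is covered by exactly one edge of $Y_H$, and $\psi(H)=H$, so
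\[
w(e')=\sum_e w(e)M(e,e').
\]
Call $e$ \emph{periodic} if $M^m(e,e)>0$ for some $m\geq 1$. The weight $w$ cannot decrease along a cycle of $M$, so it is constant there. Hence the column of a periodic arc has a single non-zero entry, which equals $1$ and lies in a periodic row. The convex hull of $K_{i+m}$ projects to $f^m(Y)$, so each edge in $e'$ has $\sum_eM^m(e,e')$ preimages in $\Gamma_{i+m}$. Thus the edges in periodic arcs are frozen. Let $P$ contain one edge from each periodic arc.

Suppose that a long arc $e'$ lies in $\core(\Gamma_i-P)$. By Lemma \ref{lem:compress}, $e'$ is crossed by the loop of some $\psi(g)$, with $g\in K_i$, which avoids $P$. The image of a periodic arc crosses a periodic arc, so the loop of $g$ avoids $P$ as well. Therefore $M(e,e')>0$ for some long arc $e$ in $\core(\Gamma_i-P)$. Repeating this, we find a periodic arc in that core, which is absurd. So the core consists of short arcs, and the claim follows.

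For as long as (b) does not apply, define sets $E_i$ of frozen edges of $\Gamma_i$ as follows. Let $E_0=\emptyset$, and let $E'$ be the preimage of $E_i$ in $\Gamma_{i+1}$. If $\core(\Gamma_{i+1}-E')$ has more than $\rho_1$ edges, then by the claim it contains a frozen edge; add one such edge to $E'$ to get $E_{i+1}$. Otherwise put $E_{i+1}=E'$. By Lemma \ref{lem:compress}, an edge is added at least once in every $\rho_1+1$ steps.

Each tree component of $\Gamma_i-E_i$ contains the base point or meets at least three ends of edges of $E_i$. Indeed, this property is preserved on taking preimages, by Lemma \ref{lem:compress}, and on deleting an edge of the core. So there are at most $2n$ tree components, and
\[
|E_i|=\chi(\Gamma_i-E_i)-\chi(\Gamma_i)\le3n.
\]
Hence (b) applies within $(3n+1)(\rho_1+1)$ steps.
\end{proof}

Given straight-line programs, one can compute in polynomial time programs for the freely reduced words, find their lengths and any specified letters, and test them for equality \cite{Loh06,Sch08}.

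\begin{proof}[Proof of Theorem \ref{thm:stable}]
Free groups of finite rank are Hopfian, so $\psi$ is injective on $\psi^n(F)$. Folding gives a small basis of this subgroup in which the restriction of $\psi$ is small. We may therefore assume that $\psi$ is injective.

We store $\Gamma(K)$ as a graph with at most $3n$ arcs, each labelled by a straight-line program. To obtain $\Gamma(\psi(K))$, one replaces each label $w$ by the reduced word $\psi(w)$, folds, and prunes hanging trees. A point of a relabelled arc at distance more than $C$ from both ends takes part in no fold. For otherwise there are points $p,p'$ on different arcs of the convex hull of $K$ with $\psi p=\psi p'$ equal to a lift of that point. An end $q$ of the first arc lies on $[p,p']$, and \eqref{eq:bcc} gives $d(\psi q,\psi p)\le C$.

So we may replace the middle of each sufficiently long label by a new letter, and fold an explicit graph with a small number of edges. Each new label is a product of small explicit words and old elements $\psi(w)^{\pm1}$, of small total length in these terms. We keep the programs unreduced, and reduce a copy whenever letters have to be read. Applying $\psi$ adds one layer of rules, so each step increases the total size by a small amount. Hence $\Gamma(\psi^J(F))$ is computed in polynomial time.

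By Proposition \ref{prop:time}, $\Gamma(H)$ is one of the boundedly many based subgraphs that are unions of arcs. For each of these we test whether its group $A$ satisfies $\psi(A)=A$, by performing one more step and comparing labels. Every such $A$ lies in $H$, so the largest is $H$. A spanning tree gives a basis. Finally, the step applied to $\Gamma(H)$ sends each arc to an explicit small path in the folded graph, which expresses $\psi|_H$ in this basis.
\end{proof}

\section{Preliminaries on automorphisms}\label{sec:prelim}
From now on $\Phi\in\aut(F)$ and $\|\Phi\|\le L$. Let $G=F\rtimes\langle t\rangle$, where $t$ acts as $\Phi$. A \emph{lift} is an element $gt$ with $g\in F$. It acts on $F$ by conjugation and on $T$ by $p\mapsto g\Phi(p)$, so all lifts have the same Lipschitz and cancellation constants. When $\Phi$ is replaced by a power, so is $t$.

\begin{lemma}\label{lem:inverse}
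The automorphism $\Phi^{-1}$ is small. If a graph $X$ has a small number of edges and a homotopy equivalence $X\to R$ sends edges to small paths, then $\tX\to T$ is a quasi-isometry with small constants.
\end{lemma}

\begin{proof}
Ladra, Silva and Ventura \cite{LSV16}, using \cite{AB12}, prove that the outer class of the inverse of a small automorphism has a small representative. Apply this to the extension of $\Phi$ to $F*\langle z\rangle$ fixing $z$. We get $g$ such that $gzg^{-1}$ and all $g\Phi^{-1}(x)g^{-1}$, for $x$ in the basis, are small. Then $g=g_0z^k$ with $g_0$ small, so the reduced words $z^k\Phi^{-1}(x)z^{-k}$ are small. For the second statement, apply the first to the basis given by a spanning tree of $X$.
\end{proof}

Thus lifts are quasi-isometries of $T$ with small constants. They commute, up to a small error, with medians and with closest-point projections to subtrees. They carry the minimal subtree $T_B$ of a finitely generated subgroup $B\neq 1$ to within small Hausdorff distance of the minimal subtree of its image. We use these facts without comment.

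\begin{lemma}\label{lem:period}
There is a bounded $\kappa\ge1$ such that any two lifts with $s_1^p=s_2^p$ for some $p\ge1$ satisfy $s_1^\kappa=s_2^\kappa$.
\end{lemma}

\begin{proof}
The subgroups $\fix(\Phi^{k!})$ have rank at most $n$ \cite{BH92}, and each is a free factor of the next \cite{DS75}. So they stabilise, and $\Phi$ has finite order on their union. This order is bounded, as finite subgroups of $\aut(F_r)$ embed in $\operatorname{GL}_r(\mathbb Z)$. Hence periodic elements have bounded period. Now extend conjugation by $s_1$ to $F*\langle z\rangle$ by $z\mapsto s_1s_2^{-1}z$. Its $k$-th power sends $z$ to $s_1^ks_2^{-k}z$.
\end{proof}

\p{Passing to powers}
A subgroup of bounded rank has a small basis as soon as it is generated by small elements, since its Stallings graph then has a small number of edges. If $\Phi$ preserves such a subgroup, then its restriction is small in the basis given by a spanning tree.

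\begin{lemma}\label{lem:powers}
If Theorem \ref{thm:bounds}\ref{S} or \ref{Q} holds for a bounded power of $\Phi$, then it holds for $\Phi$. The same is true of the conjunction of \ref{F} and \ref{T}.
\end{lemma}

\begin{proof}
For \ref{S} and \ref{Q}, pass to an arithmetic progression of times, and use Lemma \ref{lem:inverse} for the last few steps.

Suppose \ref{F} and \ref{T} hold for $\Phi^k$, and put $P=\fix(\Phi^k)$. This subgroup has a small basis and contains $\fix(\Phi)$. If $y^{-1}\Phi(y)$ is small then so is $y^{-1}\Phi^k(y)$, so $y=y_1y_0$ with $y_1\in P$ and $y_0$ small. Then $y_1^{-1}\Phi(y_1)$ is small. Replacing $F$ by $P$, we may therefore assume $\Phi^k=\mathrm{id}$.

The group $F\rtimes\mathbb Z/k$ is now given by a multiplication table of small size over $F$. S\'enizergues and Wei\ss\ \cite[Result (B)]{SW18} prove that, for such a virtually free presentation, there are a graph of finite groups and an isomorphism from its fundamental group to the given group, both of polynomial size. Let $Y$ be the Bass--Serre tree. Then $Y/F$ has a small number of edges, and the orbit map gives a map $Y\to T$ which is $F$-equivariant, sends edges to small paths, and commutes with $t$ up to a small error. By Lemma \ref{lem:inverse} it is a quasi-isometry with small constants.

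A point of $Y$ near its image under $t$ is near the fixed subtree $Y^t$. If $p$ and $gp$ lie in $Y^t$, with $g\in F$, then $\Phi(g)=g$, because $F$ acts freely. So the connected graph $Y^t/\fix(\Phi)$ embeds in $Y/F$ and has a small number of edges. Both \ref{F} and \ref{T} follow.
\end{proof}

\p{Free factor systems}
We use the standard facts in \cite[Section 2.6]{BFH00}. A \emph{free factor system} is the set of conjugacy classes of the non-trivial factors $A_i$ in a decomposition $F=A_1*\dots*A_k*F'$. It is \emph{proper} if it is not $\{[F]\}$. It \emph{carries} the subgroups conjugate into some $A_i$, and this orders the systems, with chains of bounded length. Any collection of subgroups is carried by a unique smallest system.

The \emph{volume} of $B$ is the number of edges of $T_B/B$, and the volume of a system is the sum of the volumes of its members. The smallest system carrying given subgroups has volume at most the sum of their volumes. Indeed their cores map onto its cores, as otherwise their image would define a smaller system.

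\p{Train tracks}
A \emph{free splitting} is a non-trivial minimal simplicial $F$-tree $S$ with trivial edge stabilisers. We call a vertex $v$ \emph{non-trivial} if its stabiliser $F_v$ is. Such stabilisers have rank less than $n$.

Let $f\colon S\to S$ be $\Phi$-equivariant, sending vertices to vertices and edges to non-degenerate reduced paths. A \emph{turn} is a pair of directions at a point. It is \emph{illegal} if some iterate of $f$ identifies the two directions. A path is \emph{legal} if it contains no illegal turn, and $f$ is a \emph{train track map} if the images of edges are legal. We write $f_\#(\gamma)$ for the tightened image of a path $\gamma$. It has no more illegal turns than $\gamma$.

If $\cB$ is a maximal proper free factor system invariant under $\Phi$, then there is a train track map with irreducible transition matrix on a free splitting with vertex group system $\cB$. The splitting can be taken to have no vertices of valence two, and so a bounded number of orbits of edges. This is \cite[Theorem 1.7]{BH92} and its proof when $\cB$ is empty, and \cite{Lym22} in general. Let $\lambda$ be the Perron--Frobenius eigenvalue. If $\lambda=1$ then $f$ is an automorphism of $S$. If $\lambda>1$, we metrise $S$ so that $f$ stretches legal paths by $\lambda$ and the shortest edge has length $1$. Then $f^k$ has cancellation constant at most $\lambda^k\nu$, where $\nu$ is the total length of $S/F$ \cite[Lemma 3.1]{BFH97}.

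\begin{definition}\label{def:small}
A \emph{small representative} of $\Phi$ consists of a graph $X$ as in Lemma \ref{lem:inverse}, a subgraph $Z$ with non-contractible components, and a map $X\to X$ which represents the outer class of $\Phi$, sends edges to small paths, and preserves each component of $Z$. We require that collapsing the components of the preimage $\tZ\subset\tX$ gives a free splitting $S$, with a bounded number of orbits of edges, on which the induced map $f$ is of one of two types:
\begin{enumerate}[label=(\Roman*)]
\item\label{I} $S/F$ has one edge, and $f$ is an automorphism of $S$ acting trivially on $S/F$;
\item\label{II} $f$ is a train track map with primitive transition matrix and $\lambda\ge2$.
\end{enumerate}
\end{definition}

\section{Existence of small representatives for powers of $\Phi$}\label{sec:small}
\begin{proposition}\label{prop:small}
If $n\ge2$ then some bounded power of $\Phi$ has a small representative.
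\end{proposition}

We keep a proper invariant free factor system $\cF$ of small volume, initially empty. If the argument below produces a strictly larger proper system of small volume, invariant under a bounded power of $\Phi$, then we start again with that system and that power. This can happen only a bounded number of times. So we may assume:
\begin{itemize}
\item[$(*)$] every proper system of small volume that we construct, which carries $\cF$ and is invariant under a bounded power of $\Phi$, equals $\cF$.
\end{itemize}

Choose a maximal proper invariant system $\cB$ carrying $\cF$; its volume is unknown. Take a train track map $f\colon S\to S$ with vertex group system $\cB$. If $\lambda>1$ and the matrix is not primitive, then a bounded power preserves a proper subgraph containing a legal loop, and we enlarge $\cB$ and repeat. So, after passing to a bounded power, each member of $\cB$ is invariant and one of the following holds. Either $\lambda=1$ and $f$ acts trivially on $S/F$, or $\lambda\ge2$ and the matrix is primitive.

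Let $B$ be a vertex group of $S$, and let $D$ be small and at least the volume of $\cF$. Apply Lemma \ref{lem:gap} to $T_B$ and a lift normalising $B$. For $V$ take the branch points of $T_B$, together with the orbits of a bounded number of \emph{marked} vertices, each of which is moved a small distance by some lift normalising $B$. We get a tree $Y_B$ on which these lifts act by automorphisms. (If $V$ is empty then $B$ is cyclic. In that case let $Y_B$ be a point if $B$ has volume at most $D$, and let $Y_B=T_B$ otherwise.)

A subgroup of $B$ of volume at most $D$ crosses no long arc, so it is elliptic in $Y_B$. The vertex groups of all the $Y_B$ form a proper invariant system of small volume which carries $\cF$. By $(*)$,
\begin{equation}\label{eq:YB}
\text{the vertex groups of the trees $Y_B$ form the system $\cF$.}
\end{equation}

\subsection{The case $\lambda=1$}
Here $G$ acts on $S$, and each edge is fixed by a unique lift.

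\begin{lemma}\label{lem:blowup}
After passing to a bounded power, there is a free splitting with vertex group system $\cF$ on which $G$ acts, with trivial action on the quotient by $F$.
\end{lemma}

\begin{proof}
Let $e$ be an edge of $S$ at a vertex with stabiliser $B\ne1$, and let $s$ be the lift fixing $e$. The points of $\partial F$ lying beyond $e$ form a non-empty compact $s$-invariant set, disjoint from $\partial B$. Its projection to $T_B$ is therefore finite. Let $W$ be the convex hull of this projection. Then $s(W)$ lies in a small neighbourhood of $W$. The composition of $s$ with projection to the finite tree $W$ has a fixed point, so some vertex $q_e\in T_B$ is near $s(q_e)$.

Mark such a vertex for each $B$-orbit of edges $e$. Then $s$ fixes the image of $q_e$ in $Y_B$. So we can blow up each non-trivial vertex of $S$ to the corresponding $Y_B$, equivariantly for $G$, attaching $e$ at that image. By \eqref{eq:YB} the new tree has vertex group system $\cF$. It has a bounded number of orbits of edges, and a bounded power acts trivially on the quotient.
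\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small} when $\lambda=1$]
Let $S$ now be the splitting of Lemma \ref{lem:blowup}. Two edges meeting at a trivial vertex are fixed by the same lift. So if $\cF$ is empty then a lift fixes all of $S$ and $\Phi$ is inner. The rose, with $Z$ all but one petal, is then a small representative. Assume that $\cF$ is non-empty.

Let $Z$ be the disjoint union of the cores of $\cF$, which has a small number of edges. Choose a graph $X\supset Z$ giving the splitting $S$, and a homotopy equivalence $h\colon X\to R$ which sends edges to edges and is the natural immersion on $Z$. Consider two edges of $X$ with the same origin $x$ and the same label, whose other ends are not both in $Z$. We fold them in each of the following situations: $x\notin Z$; one of them lies in $Z$; or their lifts at a common vertex of $\tX$ are fixed in $S$ by the same lift. Such a fold keeps $Z$ embedded, and changes $S$ by a $G$-equivariant fold or collapse. We also prune hanging trees. These moves preserve the conclusion of Lemma \ref{lem:blowup} and reduce the number of edges, so we may assume that none is possible.

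A \emph{connector} is a non-trivial reduced path in $\tX$ meeting $\tZ$ exactly in its endpoints. We claim that there is a small connector. If two edges with the same origin and label both end in $Z$, then there is a connector of length at most two. Suppose that this does not happen. Then $h$ is injective on each connector, and there is no cancellation between a connector and an edge of $\tZ$. So a connector from the component over $v$ to the component over $a$ maps onto the bridge between the disjoint subtrees $T_{F_v}$ and $T_{F_a}$. In $S$ it is fixed by a single lift. This lift normalises $F_v$ and $F_a$, so it moves the ends of the bridge a small distance.

Consider two connectors leaving a vertex $z$ over $v$ along different edges with the same label. They are fixed by lifts $s$ and $gs$, where $g\in F_v$, and $g\ne1$ since no fold is possible. Suppose that their bridges share a point $q$ at distance $D'$ from $h(z)$. Then $s(q)$ is near the first bridge and $gs(q)$ is near the second. If $D'$ exceeds a suitable small number, both points are far enough along to project to $h(z)$ in $T_{F_v}$. Then $g$ fixes $h(z)$, a contradiction. So, for some small $D'$, fewer than $D'$ edges cancel between consecutive connectors.

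If every connector had length greater than $2D'+2$, then every element hyperbolic in $S$ would have cyclic length greater than $2$. But by Serre's lemma some basis element, or product of two, is hyperbolic in $S$. This proves the claim.

The union of $Z$ and the image of a small connector defines an invariant free factor system of small volume, strictly larger than $\cF$. By $(*)$ it is not proper, so this union is $X$. Hence $X$ has a small number of edges. Enlarge $Z$ to the complement of one open edge. The components of $\tZ$ are within small Hausdorff distance of the minimal subtrees of their stabilisers. So, by Lemma \ref{lem:inverse}, $\Phi$ is represented by a small map preserving $Z$. This is a small representative of type \ref{I}.
\end{proof}

\subsection{The case $\lambda\ge2$}
A \emph{tile of level $k$} is a path $f^k(e)$, where $e$ is an edge. Since $S$ has a legal axis and there is an equivariant Lipschitz map $T\to S$, we have $\lambda\le\|\Phi\|$. By primitivity, $\nu$ is at most a bounded power of $\lambda$. Precomposing the action on $S$ with a power of $\Phi$ gives another splitting with the same map $f$ and the same system $\cB$. We call this a \emph{shift} of $S$.

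\begin{lemma}\label{lem:locate}
After shifting $S$, there is an equivariant map $\pi$ from the edges of $S$ to the vertices of $T$ such that:
\begin{enumerate}
\item\label{loc1} any two edges in a tile of bounded level have images near each other;
\item\label{loc2} $\pi(e')$ is near $\Phi(\pi(e))$ whenever $e'\subset f(e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard the ends of $S$ as points of $\partial F$. For an edge path $\sigma$, let $\sigma^-$ and $\sigma^+$ be the sets of ends behind and ahead of it. For $j\in\mathbb Z$, let $I_j(\sigma)$ be the set of edges of $T$ separating $\Phi^j\sigma^-$ from $\Phi^j\sigma^+$. It is the finite, possibly empty, segment common to all lines joining these two sets, and it grows when $\sigma$ is extended.

Every point of $\Phi^{\pm1}I_j(\sigma)$ is near all the lines defining $I_{j\pm1}(\sigma)$. If two points are within $C'$ of all these lines, then all but $C'$ at each end of the segment between them is common to the lines. Hence there is a small $L'$ with
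\begin{equation}\label{eq:vis}
|I_{j+1}(\sigma)|\le L'(|I_j(\sigma)|+1).
\end{equation}
Moreover, if $I_j(\sigma)$ and $I_{j+1}(\sigma)$ are non-empty, then the latter lies near $\Phi I_j(\sigma)$. Next, let $\sigma$ be legal, and let $\sigma'\subset f^k(\sigma)$ stay more than $\lambda^k\nu$ from both ends. Bounded cancellation gives $\Phi^k\sigma^\pm\subset(\sigma')^\pm$, so
\begin{equation}\label{eq:vis2}
I_j(\sigma')\subset I_{j+k}(\sigma).
\end{equation}

Choose a tile $\sigma_0$ of bounded level which crosses every orbit of edges at distance more than $\nu$ from its ends. By \eqref{eq:vis2}, $I_j(f^ke)$ lies in a translate of $I_{j+k}(\sigma_0)$, for every edge $e$. Sufficiently long paths $\sigma$ have $I_0(\sigma)\ne\emptyset$, by bounded cancellation for any graph giving the splitting $S$. So $I_k(\sigma_0)\ne\emptyset$ for all large $k$.

On the other hand, $I_j(\sigma_0)$ is empty for some $j<0$. Take $g$ with legal axis. The axis of $\Phi^k(g)$ contains $N_k$ edge-disjoint translates of $\sigma_0$ per period, where $N_k\to\infty$. Their segments $I_{-k}$ lie on the axis of $g$ in $T$. These segments are edge-disjoint, because an end branching off between two translates lies ahead of one and behind the other. So they are empty once $N_k>|g|$.

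Fix $j$ with $I_{j-1}(\sigma_0)$ empty and $I_j(\sigma_0)$ non-empty. By \eqref{eq:vis}, $I_j$ is small on every tile of bounded level. Choose a bounded $m$ such that every tile of level $m$, or of level $m+1$, still contains a translate of $\sigma_0$ after more than $\lambda\nu$ is removed from each end. Let $\pi(e)$ be a vertex of the non-empty segment $I_j(f^me)$, chosen so that $\pi(ge)=\Phi^{j+m}(g)\pi(e)$. After a shift, $\pi$ is equivariant.

The edges of $f^k(e)$ have images in $I_j(f^{m+k}e)$, which gives \eqref{loc1}. For \eqref{loc2}, put $\sigma=f^m(e)$, and let $\sigma'$ be $f(\sigma)$ with its ends removed as above. Then $I_j(\sigma')$ is non-empty. It lies in the small segment $I_j(f\sigma)$, which contains $\pi(e')$. By \eqref{eq:vis2} it also lies in $I_{j+1}(\sigma)$, so it is near $\Phi(\pi(e))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small} when $\lambda\ge2$]
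Call a turn \emph{$k$-taken} if it occurs in a tile of level at most $k$. These turns generate an equivalence relation on the edges of $S$. We consider only bounded $k$, large enough that some tile of level $k$ crosses every orbit of oriented edges up to reversal, and crosses one of them twice in the same direction. Then all the classes are translates of one another, and the stabiliser $A_k$ of a class is not elliptic in $S$.

A class is a connected graph, with the edges of $S$ as vertices and the $k$-taken turns as edges. Its quotient by $A_k$ has a small number of edges, and $\pi$ sends adjacent vertices to nearby points. So $A_k$ has small volume. Also $f$ sends a class for $k$ into a class for $k+1$, so $\Phi(A_k)$ is conjugate into $A_{k+1}$.

Let $\cG_k$ be the smallest free factor system carrying $\cF$ and $A_k$. These systems increase, so $\cG_k=\cG_{k+1}$ for some bounded $k$, which we now fix. Then $\cG_k$ carries its own image, so it is invariant. It has small volume and is strictly larger than $\cF$. By $(*)$,
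\begin{equation}\label{eq:fills}
\text{there is no free splitting in which $A_k$ and $\cF$ are all elliptic.}
\end{equation}

The $k$-taken turns at a vertex $v$ also generate an equivalence relation on the directions at $v$. As above, the stabiliser of a class $W$ is generated by elements moving $\pi(e)$ a small distance, for any chosen $e\in W$, and it has small volume. Choose $D$ to exceed these volumes. If $B=F_v$ is non-trivial, then the stabiliser of each class is elliptic in $Y_B$.

Suppose that some $Y_B$ is not a point. Blow up $v$ to $Y_B$, attaching each class of directions at a single vertex, and then collapse the original edges. The result contradicts \eqref{eq:fills}. So $\cB=\cF$, by \eqref{eq:YB}.

Suppose next that a class $W$ has trivial stabiliser and does not contain all directions at $v$. Pull $W$ and its translates away from their vertices along a new orbit of edges, and collapse the original edges. This too contradicts \eqref{eq:fills}.

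Consequently, at a trivial vertex all the incident edges have images near one another. At a non-trivial vertex $v$, each incident edge $e$ has $\pi(e)$ moved a small distance by a non-trivial element of $F_v$, so $\pi(e)$ is near $T_{F_v}$.

Form $\tX$ from $S$ by replacing each non-trivial vertex $v$ with $T_{F_v}$, attaching each edge $e$ at the point closest to $\pi(e)$. Let $\tZ$ be the union of these subtrees. Map $\tX$ to $T$ by the inclusion on each subtree, sending each trivial vertex to the image of an incident edge. The quotient $X$ is as in Lemma \ref{lem:inverse}. By Lemma \ref{lem:locate}\eqref{loc2}, $f$ is induced by a map of $\tX$ which preserves $\tZ$ and agrees with $\Phi$ on vertices up to a small error in $T$. By Lemma \ref{lem:inverse}, this map sends edges to small paths. We have a small representative of type \ref{II}.
\end{proof}

\section{Illegal turns and Nielsen paths}\label{sec:nielsen}
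In this section we assume Theorem \ref{thm:bounds} in ranks less than $n$, and we fix a small representative of $\Phi$. By Lemma \ref{lem:inverse} we may measure lengths in $\tX$, from a base vertex $o$ near $t(o)$. Here $t$ denotes the lifted map of $\tX$, which induces $f$ on $S$.

For a non-trivial vertex $v$ of $S$, let $\tZ_v$ be the corresponding component of $\tZ$. Let $d_v(p,p')$ be the length of $[p,p']\cap\tZ_v$, taken to be $0$ if this is empty. It is the distance between the projections of $p$ and $p'$ to $\tZ_v$. Note that $f$ permutes the non-trivial vertices.

A \emph{pseudo-orbit} is a sequence $p_k$ with $p_{k+1}$ near $t(p_k)$. Part \ref{Q} of Theorem \ref{thm:bounds} says that two pseudo-orbits of small length, which are near at the first and last times, are near throughout. To see the equivalence, put $y_0=1$ and $y_{k+1}=\Phi(y_k)u_k^{-1}$, and compare $y_k$ with $y_kx_k$.

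\begin{lemma}\label{lem:turn}
Let $p_k,p_k'$ be pseudo-orbits, for $0\le k\le M$ with $M$ small. Let $v_k=f^k(v_0)$ be non-trivial vertices. If $d_{v_k}(p_k,p'_k)$ is small for $k=0$ and $k=M$, then it is small for all $k$.
\end{lemma}

\begin{proof}
The projections of $p_k$ and $p'_k$ to $\tZ_{v_k}$ are pseudo-orbits. Identify the trees $\tZ_{v_k}$ with one another by deck transformations, so that $t$ becomes a fixed small lift of the map on one component of $Z$. Now apply \ref{Q} in smaller rank.
\end{proof}

For the rest of the section the representative is of type \ref{II}. Then $\lambda$, $\nu$ and the cancellation constant $C_f=\lambda\nu$ are small. Since $\lambda\ge2$, a legal subpath of length $2C_f+x$ in $\gamma$ leaves a subpath of length at least $\lambda^kx$ in $f^k_\#(\gamma)$. Put $\ell_0=2C_f+1+2\nu$.

There is a bounded number of orbits of illegal turns. Indeed, two directions in the same $F$-orbit are never identified by an iterate of $f$, because edge stabilisers are trivial.

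A \emph{Nielsen path} will mean a path $\rho$ in $S$ with exactly one illegal turn, its \emph{tip}, such that $f_\#^p(\rho)=g\rho$ as oriented paths for some $p\ge1$ and $g\in F$. Its endpoints need not be vertices. If $x$ is the length cancelled at the tip by $f^p$, then each of its two legal segments has length $x/(\lambda^p-1)$. So a path contains at most one Nielsen path with a given tip. The two segments have length at most $C_f$, and each of their points other than the endpoints of $\rho$ is eventually cancelled.

\subsection{Illegal turns which persist}
By the \emph{legal segments} of a path we mean its maximal legal subpaths.

\begin{lemma}\label{lem:persist}
Fix $r\ge2$ and a small $\ell\ge\ell_0$, and allow the exponents to depend on $r$. There are a small $J$ and a set $\mathcal R$ of a small number of orbits of Nielsen paths, with the following property. Let $\delta_0,\dots,\delta_J$ be edge paths with $\delta_{k+1}\subset f_\#(\delta_k)$, each having exactly $r$ legal segments, all of length at most $\ell$. Then some $\delta_k$ with $k<J$ contains a concatenation of $r-1$ Nielsen paths, each lying in $\mathcal R$ and having period at most $J$.

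If $r=5$, then the middle two illegal turns of $\delta_J$ are the tips of adjacent Nielsen paths in $\delta_J$, and these are the images of Nielsen paths in $\delta_{J-1}$.
\end{lemma}

\begin{proof}
The $i$-th legal segment of $\delta_{k+1}$ lies in the image of the $i$-th legal segment of $\delta_k$. A vertex interior to it is either the image of a vertex interior to the earlier segment, or is \emph{born} in the interior of the image of an edge. Let $j$ be least with $\lambda^j>\ell$. Tiles of level $j$ have a small number of edges. A legal segment at time $k\ge j$ lies in the image under $f^j$ of a path with at most two edges, since $f^j$ moves distinct vertices of a legal path more than $\ell$ apart.

Say that a segment is \emph{pinned} on an interval of times if the successive images of one vertex stay in its interior throughout that interval. We choose small numbers $1=J_{-1}<J_0<\dots<J_r=J$ in turn, as specified below. There are $m\in\{0,\dots,r\}$ and an interval of length $J_m$ on which $r-m$ of the segments are pinned, while none of the others is pinned on a subinterval of length $J_{m-1}$. To find them, start with $m=r$, and pass to a subinterval whenever the last condition fails.

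Choose a \emph{marker} in each segment at each time in this interval. In a pinned segment take the pinning vertex. In the other segments take an edge at the last time and pull it back, so that each marker edge maps over the next. A \emph{piece} is the subpath from the marker of one segment to the marker of the next, including the markers.

Discard the first $J_{m-1}+j+1$ times. The part of a pinned segment on either side of its marker is then an initial part of a tile of level $j$. Any other segment lies in the image under $f^j$ of a path with at most two edges, whose middle vertex was born at most $J_{m-1}$ steps earlier. The turn at that vertex is an iterated image of a turn in a tile of level one. As edge stabilisers are trivial, the orbit of an edge path is determined by the orbits of its turns. So the pieces lie in a set of orbits, independent of the $\delta_k$, whose size is at most a small multiple of $J_{m-1}^2$.

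Take $J_m$ large enough that, at two remaining times $k<k+p$, all $r-1$ pieces lie in the same orbits. If a piece at time $k+p$ is $g$ times the piece at time $k$, then $g^{-1}f^p$ has a unique fixed point in each of its two markers. Adjacent pieces give the same point in their common marker; if this marker is an edge then they have the same $g$. The two fixed points of a piece are distinct, for otherwise both directions of its illegal turn would be fixed. The path between them is invariant under $g^{-1}f_\#^p$, so it is not legal, and it is a Nielsen path. It is determined by the piece, which gives the set $\mathcal R$.

Finally let $r=5$. For $i\ge0$, the path $f^i_\#(\delta_k)$ contains the concatenation of the images of the four Nielsen paths. Its subpath $\delta_{k+i}$ contains all four tips, and therefore the middle two Nielsen paths.
\end{proof}

\begin{lemma}\label{lem:few}
There is a small number of orbits of Nielsen paths, and each lifts to a small path in $\tX$.
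\end{lemma}

\begin{proof}
Let $\rho$ be a Nielsen path. Apply Lemma \ref{lem:persist}, with $r=2$, to the smallest edge paths containing the $f^k_\#(\rho)$. Some iterate of $\rho$ lies in $\mathcal R$ and has small period $p$. Modulo $F$, the path $\rho$ is itself one of the $p$ iterates of that path. This proves the first statement.

The path $\rho$ has a small number of edges, so it remains to bound $d_v$ for each non-trivial vertex $v$ in its interior. Write $f_\#^p(\rho)=g\rho$. The vertices $(g^{-1}f^p)^i(v)$, for $i\in\mathbb Z$, are distinct. For otherwise $v$ is periodic, and then its distance to the fixed endpoint of its legal segment would be both periodic and expanded. So for some small $i<0$ and some small $i>0$ these vertices lie outside $\rho$. The endpoints of the lifted iterates of $\rho$ form two pseudo-orbits, and Lemma \ref{lem:turn} applies.
\end{proof}

\subsection{The limit tree}
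The pseudometric $\lim_k\lambda^{-k}d(f^kx,f^ky)$ on $S$ defines an $\mathbb R$-tree $S_\infty$, in which legal paths embed isometrically. The group $F$ acts minimally on it with trivial arc stabilisers, and every lift acts as a homothety of ratio $\lambda$ \cite[Section II]{GJLL98}. Point stabilisers have rank less than $n$ \cite[Theorem III.2]{GL95}. Let $Q$ be the unique fixed point of $t$ in the metric completion, and let $P$ be its stabiliser in $F$. Then $\Phi(P)=P$ and $\fix(\Phi)\le P$.

Let $\cN$ be the graph whose edges are the Nielsen paths, and whose vertices are their endpoints together with the non-trivial vertices of $S$. These points are periodic modulo $F$, so $f$ acts on $\cN$ as an automorphism. All vertices of a component of $\cN$ have the same image in $S_\infty$, and we say that the component lies \emph{over} that point.

\begin{lemma}\label{lem:limit}\leavevmode
\begin{enumerate}
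\item\label{lim1} At most one component of $\cN$ lies over each point of $S_\infty$.
\item\label{lim2} There is a small $m$ such that each element of length at most $L$ is elliptic in $S_\infty$ or has translation length at least $\lambda^{-m}$.
\item\label{lim3} If $P\ne1$ then $P$ is the stabiliser of a component of $\cN$ over $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{lim1} Let $w\neq w'$ be vertices of $\cN$ with the same image, and put $\gamma_k=[f^kw,f^kw']$. These paths are not legal, and their legal segments have length at most $2C_f$. Their number $r$ of legal segments is eventually constant. Apply Lemma \ref{lem:persist} to the smallest edge paths containing them. For some $k$ we get a concatenation of Nielsen paths whose first point $w_1$ is joined to $f^kw$ by a legal path.

If $f^kw$ were interior to the first Nielsen path, then the first illegal turn of $\gamma_k$ would eventually disappear. If it lay outside, then the first legal segment would grow without bound. So $w_1=f^kw$, and likewise at the other end. Thus $f^kw$ and $f^kw'$ lie in one component, and so do $w$ and $w'$.

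\eqref{lim2} Let $g$ be hyperbolic in $S$, and let $\gamma_k$ be the axis of $\Phi^k(g)$. If $\gamma_k$ is legal or has a legal segment longer than $\ell_0$, then $g$ has translation length at least $\lambda^{-k}$ in $S_\infty$. The number of illegal turns per period is initially small and never increases. So, if neither alternative occurs before a suitable small time, this number is constant for $J$ consecutive steps. Apply Lemma \ref{lem:persist} to every five consecutive legal segments. We find that some $\gamma_k$ is a concatenation of Nielsen paths, so $g$ is elliptic in $S_\infty$.

\eqref{lim3} Let $1\ne g\in P$, so that $Q$ is the only point fixed by $g$. Either $g$ fixes a vertex of $S$ or, by the argument for \eqref{lim2}, the axis of some $\Phi^k(g)$ is a concatenation of Nielsen paths. In both cases $g$ preserves a component of $\cN$, which must lie over $Q$. Now apply \eqref{lim1}.
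\end{proof}

If there is a component $N$ over $Q$, let $\widehat N\subset\tX$ be the union of the lifts of its Nielsen paths and the trees $\tZ_v$ for its non-trivial vertices $v$. This is a $P$-invariant subtree, and $\widehat N/P$ has small diameter by Lemma \ref{lem:few}. Hence
\begin{equation}\label{eq:Psmall}
\text{if $o$ is near $\widehat N$ then $P$ has a small basis.}
\end{equation}

\begin{lemma}\label{lem:dichotomy}
Let $p,p'$ be vertices of $\tX$, each near its image under $t$. Then either $p$ is near $p'$, or $N$ exists and $p$ is near $\widehat N$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the image of $[p,p']$ in $S$. The paths $\sigma$ and $f_\#(\sigma)$ agree apart from small initial and terminal parts. If $\ell$ is the greatest length of a legal segment of $\sigma$, then $\lambda\ell-\ell$ is small, so $\ell$ is small. Take $J$ from Lemma \ref{lem:persist} for $r=5$ and this bound.

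Number the illegal turns of $\sigma$ by $1,\dots,m$. For some small $b$, the turns with $b<i<m-b$ are also turns of $f_\#(\sigma)$. Let $\beta(i)$ be the number of the turn of $\sigma$ which ends the legal segment whose image arrives at turn $i$. The function $\beta$ is strictly increasing. So $|\beta(i)-i|\le b$, and $\beta(i+1)=\beta(i)+1$ with at most $2b$ exceptions. When this equation holds, the segment between turns $i$ and $i+1$ lies in the image of the segment between turns $\beta(i)$ and $\beta(i+1)$.

Call $i$ \emph{good} if, for every $k\le J$, the map $\beta^k$ is defined on $i-2,\dots,i+3$ and sends them to consecutive integers. As $\beta$ is injective, all but a small number of $i$ are good. If $i$ is good then, by Lemma \ref{lem:persist}, turns $i$ and $i+1$ are the tips of adjacent Nielsen paths $\rho_i,\rho_{i+1}\subset\sigma$, and $\rho_i=f_\#(\rho_{\beta(i)})$. If all integers within $b$ of $i$ are good, then $\rho_i$ and $\rho_{\beta(i)}$ lie in the same component of $\cN$. That component is preserved by $f$, so it is $N$. Therefore all but a small number of the edges and vertices of $\sigma$ are covered by Nielsen paths of $N$ contained in $\sigma$.

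Let $v$ be a non-trivial vertex whose image in $S_\infty$ is not $Q$. The vertices $v_k=f^k(v)$, for $k\in\mathbb Z$, are distinct, and none is a vertex of $N$. All but a small number of them lie outside $\sigma$ or in the interior of a Nielsen path in $\sigma$. For these, $d_{v_k}(p,p')$ is small by Lemma \ref{lem:few}. So this quantity is small for some small $k<0$ and some small $k>0$. Lemma \ref{lem:turn}, applied to the constant sequences $p$ and $p'$, shows that $d_v(p,p')$ is small.

Follow $\sigma$ until it first meets a vertex of $N$, or to its end if it meets none. This initial part has a small number of edges, and $d_v(p,p')$ is small at each non-trivial vertex on it that is not in $N$. So it lifts to a small path from $p$ to $\widehat N$ or to $p'$.
\end{proof}

\section{Proof of Theorem \ref{thm:bounds}}\label{sec:proof}
We induct on $n$. For $n=1$ we have $\Phi=\pm\mathrm{id}$ and all four statements are immediate. Let $n\ge2$. By Proposition \ref{prop:small} and Lemma \ref{lem:powers}, we may assume that $\Phi$ has a small representative. We keep the notation of Section \ref{sec:nielsen}, and write $\bar p$ for the image in $S$ of $p\in\tX$. We prove \ref{Q} and \ref{S} first, so that both are available for all automorphisms of rank $n$ when we come to \ref{F} and \ref{T}.

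\subsection{Orbits}
\begin{proof}[Proof of \ref{Q}]
Let $p_k,p_k'$ be pseudo-orbits of vertices which are near at times $0$ and $M$, and put $\sigma_k=[\bar p_k,\bar p'_k]$. Then $\sigma_{k+1}$ and $f_\#(\sigma_k)$ agree apart from small initial and terminal parts.

In type \ref{I}, the length of $\sigma_k$ changes by a small amount at each step, so it stays small. In type \ref{II}, the number of illegal turns increases by a small amount at each step, so it stays small. Also, a legal segment longer than a suitable small number gives rise to a longer one at the next step. As $\sigma_M$ is small, all legal segments are small. So in both types $\sigma_k$ has a small number of edges. By Lemma \ref{lem:turn}, every $d_v(p_k,p_k')$ is small. Hence $p_k$ is near $p'_k$.
\end{proof}

\begin{proof}[Proof of \ref{S}]
Put $s_1=ut$ and $s_2=x(v^{-1}t)x^{-1}$. Then $\theta^k(x)x^{-1}=s_1^ks_2^{-k}$. Renaming, \ref{S} is equivalent to the following statement. \emph{If lifts $t,s$ move $o$ a small distance and $c=t^Ms^{-M}$ is small, then $M$ is small or $t^p=s^p$ for some $p\ge1$.}

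\emph{Type \ref{I}.} Replace $t$ and $s$ by their $\kappa$-th powers. By Lemma \ref{lem:period}, applied to $t$ and the lift fixing an edge, every $t$-periodic edge is then fixed by $t$.

The distance between $t^{-M}\bar o$ and $s^{-M}\bar o$ is small. So, unless $M$ is small, $t$ and $s$ have the same translation length in $S$. Suppose this length is positive. Unless $M$ is small, their axes then share an oriented segment exceeding it by at least one edge. So $t$ and $s$ agree on an edge, and $t=s$.

Suppose that both are elliptic. The path from $\bar o$ to the fixed subtree of $t$ is the first half of $[\bar o,t\bar o]$, so it lifts to a small path from $o$. The same holds for $s$. If the two fixed subtrees meet, then one of these paths ends at a common fixed vertex $v$, and we apply \ref{S} in $F_v$.

Otherwise the bridge from the fixed subtree of $t$ to that of $s$ lifts to a path near $o$. Let $e$ and $e'$ be its first and last edges, and $v$ its first vertex. Then $e$ is not $t$-periodic. The edge $s^{-M}e'$ is incident to the last vertex of the bridge. So, for $M\ge1$, the path from $e$ to $ce'=t^Ms^{-M}e'$ passes through $v$ and $t^Me$. This path lifts to a small path in $\tX$. Let $s'$ be the lift fixing $e$. The element $t^M(s')^{-M}\in F_v$ sends $e$ to $t^Me$, so it is small. By \ref{S} in $F_v$, either $M$ is small or $t^p=(s')^p$ for some $p\geq 1$. The latter would make $e$ periodic.

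\emph{Type \ref{II}.} Write $s=gt$, and assume $g\ne1$. Let $Q$ and $Q'$ be the fixed points of $t$ and $s$ in the completion of $S_\infty$. Both are near the image of $o$. The points $t^{-M}o$ and $s^{-M}o$ have images within a small multiple of $\lambda^{-M}$ of $Q$, of $Q'$ respectively, and of each other. So $d(Q,Q')$ is at most a small multiple of $\lambda^{-M}$. The same then holds for the displacement of $Q$ by each of the small elements $g$, $tgt^{-1}$ and $g\cdot tgt^{-1}$.

Unless $M$ is small, these three elements are elliptic, by Lemma \ref{lem:limit}\eqref{lim2}. By Serre's lemma, $g$ and $tgt^{-1}$ have a common fixed point. Each has only one fixed point, so this point is fixed by $t$ and equals $Q$. Thus $1\ne g\in P$. The axis of $g$ in $\tX$ lies in $\widehat N$ and passes near $o$, so $P$ has a small basis by \eqref{eq:Psmall}. Both $t$ and $s$ normalise $P$, and $c\in P$. Apply \ref{S} in $P$, which has smaller rank.
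\end{proof}

\subsection{Fixed points}
Call a point of $\tX$ \emph{almost fixed} if it is near its image under $t$. Part \ref{T} says that any two almost fixed points are near modulo $\fix(\Phi)$.

\begin{proof}[Proof of \ref{F} and \ref{T}]
\emph{Type \ref{I}, with $t$ elliptic.} Let $Y\subset S$ be the fixed subtree. If $e$ and $ge$ are edges of $Y$ then $\Phi(g)=g$. So $Y/\fix(\Phi)$ has at most one edge. As above, each almost fixed point is near an almost fixed point of $\tZ_v$ for some $v\in Y$. Choose such a point $q\in\tZ_v$ near $o$. If $Y=\{v\}$ then both statements follow from the corresponding ones for $F_v$.

Otherwise let $e=[v,v']$ be an edge of $Y$. The endpoints of its lift are almost fixed. By \ref{T} in $F_v$, we may translate $e$ by an element of $\fix(\Phi)\cap F_v$ so that its lift is near $q$. Every vertex of $Y$ is equivalent to $v$ or $v'$ under $\fix(\Phi)$. So \ref{T} follows from \ref{T} in $F_v$ and $F_{v'}$.

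The group $\fix(\Phi)$ is generated by its intersections with $F_v$ and $F_{v'}$, together with one element taking $v$ to $v'$ if there is one. The intersections have small generators by induction. The last element can be chosen small, by \ref{T} in $F_{v'}$. This gives \ref{F}.

\emph{Type \ref{I}, with $t$ hyperbolic.} Each almost fixed point is near the lift of an edge of the axis of $t$. Let $e$ and $e'$ be such edges for two almost fixed points. By symmetry we may take the first point as base point, and assume that $e'$ lies between $t^Me$ and $t^{M+1}e$ with $M\ge0$. Write $t^ke=g_ke$ with $g_k\in F$, and put $x_k=g_k^{-1}g_{k+1}$. Then
\[
g_{k+1}=\Phi(g_k)g_1,\qquad x_0=g_1,\qquad x_{k+1}=g_1^{-1}\Phi(x_k)g_1 .
\]
The element $g_1$ is small. So is $x_M$, because $t^Me$ and $t^{M+1}e$ lie between $t^{-1}e'$ and $te'$. We apply \ref{S}.

If $M$ is small then all $x_k$ with $k\le M$ are small, by \ref{Q}. So $g_M$ is small and the two points are near. Otherwise $x_p=x_0$ for some bounded $p\ge1$, by Lemma \ref{lem:period}. Then $\Phi(g_p)=g_px_pg_1^{-1}=g_p$. So $g_p$ is a small non-trivial fixed element, and it translates the axis as $t^p$ does. Modulo $g_p$ we may assume $M<p$, and \ref{T} follows.

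The group $\fix(\Phi)$ acts freely on the axis by translations, so it is trivial or generated by a single element $y$. Apply the preceding argument to $o$ and $y^{\pm1}o$. Either $y$ or a non-trivial power of $y$ is small, and this proves \ref{F}.

\emph{Type \ref{II}.} If $P=1$ then \ref{F} is trivial. Otherwise $\Phi(P)=P$, so the projection of $o$ to the minimal subtree of $P$ is almost fixed. This projection lies in $\widehat N$. In either case of Lemma \ref{lem:dichotomy}, $o$ is near $\widehat N$, so $P$ has a small basis. As $\fix(\Phi)\le P$, part \ref{F} follows by induction.

Now let $y^{-1}\Phi(y)$ be small. By Lemma \ref{lem:dichotomy}, either $y$ is small or both $o$ and $yo$ are near $\widehat N$. In the second case $y=y_1y_0$ with $y_1\in P$ and $y_0$ small, since $\widehat N/P$ has small diameter. Then $y_1^{-1}\Phi(y_1)$ is small. By \ref{T} in $P$, the coset $\fix(\Phi)y_1$ contains a small element. Hence so does $\fix(\Phi)y$.
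\end{proof}

\section{From length bounds to fixed points}\label{sec:algo}
\subsection{The algorithms}
The \emph{Goldstein--Turner graph} of $\Phi$ has vertex set $F$. For each letter $x$ of the basis or its inverse, there is an edge labelled $x$ from $g$ to $x^{-1}g\Phi(x)$, whose reverse is labelled $x^{-1}$. The path from $g$ with label $w$ ends at $w^{-1}g\Phi(w)$. In particular, the loops at $1$ read exactly the elements of $\fix(\Phi)$.

\begin{lemma}\label{lem:GT}
Given $g,g'\in F$ and $b\ge1$, one can construct a subgraph containing every reduced path of length at most $b$ from $g$ to $g'$, in time polynomial in $\|\Phi\|$, $|g|$, $|g'|$ and $b$.
\end{lemma}

\begin{proof}
At a vertex $h\ne1$, call the outgoing edge labelled by the first letter of $h$ \emph{preferred}. Call an edge \emph{exceptional} if it is preferred at neither end. If the edge labelled $x$ at $h$ is exceptional, then $x^{-1}h$ is reduced and cancels completely in $x^{-1}h\Phi(x)$. So $h^{-1}x$ is a prefix of $\Phi(x)$. Hence there are at most $2n\|\Phi\|$ exceptional edges, and we can list them.

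In a reduced path, an edge preferred at its initial vertex can only be preceded by another such edge or by an exceptional edge. The same holds for the reversed path. So it suffices to take the exceptional edges, and to follow preferred edges for $b$ steps from their endpoints and from $g$ and $g'$. Each step increases the length of the vertex by at most $\|\Phi\|+1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:aut}]
Let $L\geq 2$ bound the size of the input. Apply Lemma \ref{lem:GT} with $g=g'=1$ and $b=L^c$. By Theorem \ref{thm:bounds}\ref{F}, the component of $1$ in the resulting subgraph has fundamental group $\fix(\Phi)$. A spanning tree gives a basis.

If $v=w^{-1}u\Phi(w)$ has a solution then it has a small one, by Theorem \ref{thm:bounds}\ref{T} for the automorphism $x\mapsto u\Phi(x)u^{-1}$. So Lemma \ref{lem:GT}, with $g=u$ and $g'=v$, decides this question.

If $v=\Phi^M(u)$ with $M$ least, then $M$ is small by Theorem \ref{thm:bounds}\ref{S} and Lemma \ref{lem:period}. All the intermediate words are small, by Theorem \ref{thm:bounds}\ref{Q}. So we iterate $\Phi$ until we reach $v$ or exceed one of these bounds.
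\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Use Theorem \ref{thm:stable} to compute a basis of $H=\psi^\infty(F)$ and the automorphism $\psi|_H$. We have $\fix(\psi)=\fix(\psi|_H)$, and $H$ has rank at most $n$. Corollary \ref{cor:aut} writes out a basis of $\fix(\psi|_H)$ in terms of the basis of $H$. Its cardinality is the rank, and substituting the straight-line programs for the basis of $H$ gives the required output.
\end{proof}

\subsection{Dependence on the rank}
\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $p_1,\dots,p_r$ be the first $r$ primes and let $M$ be their product. Let $A$ be free on letters $a_{i,j}$, with $1\le i\le r$ and $j\in\mathbb Z/p_i$. Put $F=A*\langle x\rangle$, so that $n=1+\sum p_i=O(r^3)$. Define
\[
\Phi(a_{i,j})=a_{i,j+1},\qquad \Phi(x)=xu,\qquad\text{where } u=a_{1,0}\,a_{2,0}\cdots a_{r,0}.
\]
The words $\Phi^k(u)$, for $0\le k<M$, are distinct. So the positive word $U=u\,\Phi(u)\cdots\Phi^{M-1}(u)$ is not a proper power. As $\Phi(U)=u^{-1}Uu$, the element $xUx^{-1}$ is fixed.

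Let $g_0x^{\epsilon_1}g_1\cdots x^{\epsilon_m}g_m$ be a non-trivial fixed element in normal form, with $g_i\in A$ and $\epsilon_i=\pm1$. We have $m\ge1$, since $\Phi$ fixes no non-trivial element of $A$. The total exponent sum on $A$ is preserved by $\Phi$ and is non-zero on $u$. Comparing normal forms therefore gives $\epsilon_1=1$, $m\ge2$, $\epsilon_2=-1$ and $g_1=u\Phi(g_1)u^{-1}$. Iterating $M$ times shows that $g_1$ commutes with $U$, so $g_1$ is a non-trivial power of $U$.

Hence every non-trivial fixed element has at least $M\ge2^r$ distinct subwords of length $r$. For $r\geq 2$, the word generated by a straight-line program with $s$ binary rules has at most $sr$ such subwords, since each straddles the cut in some rule. So a program for the reduced word has at least $2^r/r$ rules. Free reduction increases the size of a program at most polynomially \cite{Loh06,Sch08}. So every program representing the element has size superpolynomial in $n$.
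\end{proof}

\end{document}
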